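\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{example}[lemma]{Example}
\newcommand{\Dem}{\noindent{\sc Proof:\ \ }}
\newcommand{\cqd}{\hfill$\rule{2mm}{2mm}$\par\bigskip}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ob}{\overline{\mathcal{O}}}
\newcommand{\Omb}{\overline{\Omega}}
\newcommand{\tOm}{\widetilde{\Omega}}
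\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\mm}{\mathrm{m}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\hot}{\mathrm{h.o.t.}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{\bf Bernstein polynomial and\\ saturated differentials for plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain all roots of the Bernstein polynomial of a reduced plane curve by saturating its K\"ahler differentials under an explicit operator on the normalization. For a branch with any number of characteristic exponents, the value set $\tL\supseteq\Lambda$ of the saturation gives the polynomial by a closed formula. In particular, each element of $\Lambda\setminus\Gamma$ yields an explicit root, as was known for one characteristic exponent. We also show that the branches with a fixed $\Lambda$ may share arbitrarily many further roots.
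\end{abstract}

\noindent{\it Keywords: Plane curves, values of differentials, logarithmic residues, Bernstein polynomial.}\\
2020 AMS Classification: 14H20, 32S40, 14F10.

\section{Introduction}

Let $f\in\cO_2=\CC\{x,y\}$ define a reduced singular curve $\mathcal{C}_f$, and let $\mathcal{D}$ be the ring of differential operators with coefficients in $\cO_2$. The {\it Bernstein polynomial} $b_f(s)$ is the monic polynomial of least degree with $b_f(s)f^s\in\mathcal{D}[s]f^{s+1}$. We write $\cR_f$ for the set of roots of $\widetilde b_f(s)=b_f(s)/(s+1)$.

By Malgrange \cite{Ma2}, $\cR_f=\{-(\epsilon+1);\ \epsilon\in\cE_f\}$, where $\cE_f$ is the multiset of {\it exponents} of $f$, whose cardinality is the Milnor number $\mu_f$. The {\it spectrum} $\cS_f\subset(-1,1)$ is another multiset of $\mu_f$ rational numbers, and it depends only on the topological type. One passes from $\cS_f$ to $\cE_f$ by subtracting $1$ from some positive spectral numbers. Which ones are lowered depends on the analytic type.

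For branches with one characteristic exponent, Cassou-Nogu\`es \cite{CN} decided this question by residues of integrals. Blanco studied the generic exponents of branches \cite{Bl1} and the topological roots of plane curves \cite{Bl2}. With G\'omez-L\'opez \cite{BG}, he derived from a resolution the equations of the $b_f$-strata in a $\mu$-constant family of branches, assuming that the monodromy eigenvalues are pairwise distinct.

Another approach uses the set $\Lambda_f$ of values of K\"ahler differentials of a branch. Let $\Gamma_f=\langle v_0,\ldots,v_g\rangle$ be the value semigroup and $\lambda_1=\min\Lambda_f\setminus\Gamma_f$, with $\min\emptyset=\infty$. For $g=1$, Guimar\~aes and Hernandes \cite[Theorem 4.1 and Proposition 4.4]{GH} proved that
\begin{equation}\label{GH}
-\frac{\lambda}{v_0v_1}\in\cR_f\ \ \mbox{for}\ \lambda\in\Lambda_f\setminus\Gamma_f,\qquad
-\frac{\gamma}{v_0v_1}-1\in\cR_f\ \ \mbox{for}\ \gamma\in\NN\setminus\Gamma_f,\ \gamma<\lambda_1 .
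\end{equation}
This extended a result of Senovilla-Sanz (see the account in \cite{AM}). Still for $g=1$, Alberich-Carrami\~nana and Morella \cite{AM} recovered $\lambda_1$ from $\cR_f$ and found the generic roots for fixed $\lambda_1$. For $g>1$, Theorem 2.10 of \cite{GH} produces roots without identifying them.

In this paper we determine $\cE_f$ from the differentials of an arbitrary reduced curve. Write $f=\prod_{j=1}^n(y-y_j(x))$. A function $h$ on the normalization has a component $h_j$ on each sheet $y=y_j(x)$. If $h$ vanishes over the origin, we set
\[
\cJ(dh)_j=\sum_{k\neq j}(h_j-h_k)\,d\log(y_j-y_k).
\]
This defines an operator $\cJ$ on the space $\Omb$ of holomorphic $1$-forms of the normalization. Let $\tOm_f$ be the smallest $\cJ$-stable subspace containing the K\"ahler differentials. We prove (see Theorem \ref{main}) that {\it the positive exponents of $f$, with their multiplicities, are the inverses of the eigenvalues of $\cJ$ on $\Omb/\tOm_f$.}

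For a branch, $\cJ$ is triangular with respect to the valuation, so only the value set $\tL_f$ of $\tOm_f$ matters. We give an explicit bijection $\gamma\mapsto\sigma_\gamma$ from the gaps of $\Gamma_f$ to the positive part of the multiset $\cS_f$, and prove for every $g$ (see Theorem \ref{branch}) that
\[
\cR_f=\{\sigma_\gamma-1;\ \gamma\in\NN\setminus\Gamma_f\}\ \cup\
\{-\sigma_\gamma;\ \gamma\in\tL_f\setminus\Gamma_f\}\ \cup\
\{-\sigma_\gamma-1;\ 0<\gamma\notin\tL_f\}.
\]
Moreover, $\Lambda_f\subseteq\tL_f$ and $\min\tL_f\setminus\Gamma_f=\lambda_1$. Thus both statements in (\ref{GH}) hold for all branches, with $\sigma_\gamma$ in place of $\gamma/v_0v_1$ and with no hypothesis on the monodromy (see Corollary \ref{explicit}).

One would like the roots so obtained from $\Gamma_f$ and $\Lambda_f$ to be all the roots shared by the branches with a given $\Lambda_f$. This is false already for $g=1$, and the number of additional shared roots is unbounded (see Proposition \ref{strata}). We do not give a combinatorial description of the full set of shared roots.

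Some of the tools are borrowed. The matrix defining $\cJ$ is that of the classical Jordan--Pochhammer system (cf.\ \cite{Ko}). The duality between the saturation of the Brieskorn lattice and its largest stable sublattice was used by Barlet \cite{Ba}. For logarithmic residues and their duality with K\"ahler differentials, see K.~Saito \cite{KS} and Pol \cite{Po}. The use of logarithmic forms of small degree in $y$, and of such forms along semiroots, follows Abreu and Hernandes \cite{AH}.

\section{Brieskorn Lattices and Logarithmic Forms}

In this section $f$ is reduced, but not necessarily irreducible. We first express the positive exponents through eigenvectors lying in the Brieskorn lattice, and then describe these eigenvectors on the curve.

Let $\Omega^p$ be the module of germs of holomorphic $p$-forms on $(\CC^2,0)$. On $H''=\Omega^2/df\wedge d\cO_2$ and its subspace $H'=df\wedge\Omega^1/df\wedge d\cO_2$ we have the operators
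\[
t[\omega]=[f\omega],\qquad \partial_t[df\wedge\eta]=[d\eta].
\]
The class $[\omega]$ is identified with the section $t\mapsto[\omega/df]\in H^1(F_t,\CC)$, where $F_t$ is the Milnor fibre, and $\partial_t$ extends to the Gauss--Manin connection on $H''[t^{-1}]$. Let $C_\beta$ be the generalized $\beta$-eigenspace of $t\partial_t$. Evaluation at $t\ne0$ identifies $C_\beta$ with the generalized $e^{-2\pi i\beta}$-eigenspace of the monodromy. Put
\[
\cV^{\alpha}=\bigoplus_{\alpha\le\beta<\alpha+1}\CC\{t\}C_\beta,\qquad
\cV^{>\alpha}=\bigoplus_{\alpha<\beta\le\alpha+1}\CC\{t\}C_\beta,\qquad
\widetilde{H''}=\sum_{k\ge0}(t\partial_t)^kH''.
\]
By definition, $\cE_f$ is the multiset of eigenvalues of $t\partial_t$ on $\widetilde{H''}/t\widetilde{H''}$. We denote by $\mm(\beta)$ and $\dd(\beta)$ the multiplicities of $\beta$ in $\cE_f$ and in $\cS_f$. We use the following known facts.

\begin{enumerate}
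\item[(a)] $\cV^0\subseteq H''\subseteq\cV^{>-1}$ and $H'\subseteq\cV^{>0}$. The spectrum lies in $(-1,1)$ and $\dd(\beta)=\dd(-\beta)$. For $-1<\beta\le0$, one has $\dd(\beta)=\dim\mathrm{Gr}^\beta_{\cV}H''$ and $\dd(\beta)+\dd(\beta+1)=\dim C_\beta$ (see \cite{Ma1}, \cite{SS}).
\item[(b)] $\widetilde b_f$ is the minimal polynomial of $-(t\partial_t+1)$ on $\widetilde{H''}/t\widetilde{H''}$. This space, with this operator, is the top de Rham cohomology of the $\mathcal{D}$-module $(s+1)\big(\mathcal{D}[s]f^s/\mathcal{D}[s]f^{s+1}\big)$, supported at the origin, with the operator $s$ (see \cite{Ma2}).
\item[(c)] A root $-\alpha$ of $\widetilde b_f$ has multiplicity at most $3-\alpha_f-\alpha$, where $-\alpha_f<0$ is the largest root (see \cite[Theorem 0.4]{Sa1}). Hence the roots smaller than $-1$ are simple.
\end{enumerate}
For a unit $u\in\cO_2$, conjugation by $u^s$ is an automorphism of $\mathcal{D}[s]$ fixing $s$. So (b) shows that $\cE_{uf}=\cE_f$.

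\begin{proposition}\label{duality}
The exponents lie in $(-1,1)$, we have $\mm(0)=\dd(0)$, and
\begin{equation}\label{sum}
\mm(\sigma-1)+\mm(\sigma)=\dd(\sigma-1)+\dd(\sigma)\qquad\mbox{for}\ 0<\sigma<1 .
\end{equation}
For every $\sigma>0$, the space $K_\sigma=\{u\in H'';\ t\partial_tu=-\sigma u\}$ has dimension $\mm(\sigma)$, and it contains every $t\partial_t$-stable subspace of $H''\cap C_{-\sigma}$.
\end{proposition}

\Dem Put $W=\bigoplus_{-1<\beta<0}C_\beta$, $U=W\cap H''$ and $\widetilde U=\sum_k(t\partial_t)^kU$. By (a), we have $H''=U\oplus\cV^0$ and $\dim W=2\dim U$. Hence $\widetilde{H''}=\widetilde U\oplus\cV^0$ and
\begin{equation}\label{split}
\widetilde{H''}/t\widetilde{H''}\simeq\widetilde U\oplus C_0\oplus t(W/\widetilde U).
\end{equation}
This gives the first sentence. It also shows that the positive exponents are the eigenvalues of $t\partial_t+1$ on $W/\widetilde U$. By (b) and (c), this last operator is diagonalizable.

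The intersection form $Q$ is flat, and it is nondegenerate on the part of $H^1(F_t,\CC)$ where the monodromy eigenvalues differ from $1$. For $u,u'\in W$, the function $Q(u,u')$ is single valued and is a finite linear combination of terms $t^a(\log t)^k$ with $-2<a<0$. Therefore $Q(u,u')=\langle u,u'\rangle/t$ for a nondegenerate alternating form $\langle\ ,\ \rangle$ on $W$. Differentiating, we get
\begin{equation}\label{adj}
\langle(t\partial_t+1)u,u'\rangle=\langle u,-t\partial_tu'\rangle .
\end{equation}

Let $u=[\omega]$ and $u'=[\omega']$ belong to $U$, and consider the holomorphic forms $\theta=\omega/df$ and $\theta'=\omega'/df$ on $F_t$. The boundary circles of $F_t$ are fixed by the monodromy, so $\theta$ and $\theta'$ have zero periods on them. Write $\theta=d\phi$ near $\partial F_t$, and let $\chi$ be a cut-off function equal to $1$ near $\partial F_t$. Since $\theta\wedge\theta'=0$,
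\[
Q(u,u')=\int_{F_t}(\theta-d(\chi\phi))\wedge\theta'=-\int_{\partial F_t}\phi\,\theta' .
\]
The modulus of this integral is at most $\int_{\partial F_t}|\theta|\cdot\int_{\partial F_t}|\theta'|$. This stays bounded as $t\to0$, because $f$ is a trivial fibration near $\partial F_0$. Thus $\langle u,u'\rangle=0$, and $U=U^\perp$ by dimension.

By (\ref{adj}), $\widetilde U^\perp$ is then the largest $t\partial_t$-stable subspace of $U$, and $-t\partial_t$ on $\widetilde U^\perp$ is the transpose of $t\partial_t+1$ on $W/\widetilde U$. This proves the assertions on $K_\sigma$ for $\sigma<1$. For $\sigma\ge1$ they are clear, as $H''\cap C_{-\sigma}=0$.
\cqd

From now on, $f=\prod_{j=1}^n(y-y_j(x))$ is a Weierstrass polynomial. Let $\cO_f=\cO_2/(f)$, and let $\cK=\cO_f[x^{-1}]$ be its total ring of fractions. We identify $\rho\in\cK$ with the vector of Puiseux series $\rho_j=\rho(x,y_j(x))$. The vectors that occur are those whose entries are permuted in the same way as the $y_j$ when $x$ turns around $0$. The same notation is used for $1$-forms in $\cK\,dx$. We put
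\[
\ord\rho=\ord\Big(\rho\,\frac{dx}{x}\Big)=\min_j\ord_x\rho_j,\qquad
\Tr\rho=\sum_j\rho_j,\qquad
\Res\theta=\mathrm{res}_{x=0}\Tr\theta .
\]
The holomorphic functions and $1$-forms on the normalization are $\Ob=\{\rho;\ \ord\rho\ge0\}$ and $\Omb=\{\theta;\ \ord\theta>0\}$. Let $\Omega_f\subseteq\Omb$ be the image of $\Omega^1$, that is, the K\"ahler differentials modulo torsion. It contains all forms of sufficiently large order.

For a subspace $M$ with $\Omega_f\subseteq M\subseteq\Omb$, set
\[
M^\perp=\{\rho\in\cK;\ \Res(\rho\,\theta)=0\ \mbox{for all}\ \theta\in M\}.
\]
Since $\Res$ is the sum of the usual residues on the branches, $M^\perp/\Ob$ is dual to the finite dimensional space $\Omb/M$.

Define $\cL:\cK\to\cK\,dx$ by
\[
(\cL\rho)_j=\sum_{k\ne j}(\rho_j-\rho_k)\,d\log(y_j-y_k).
\]
Grouping the terms $(j,k)$ and $(k,j)$ gives
\begin{equation}\label{sym}
\Tr(\rho'\cL\rho)=\Tr(\rho\,\cL\rho')\qquad\mbox{and}\qquad\Tr(\cL\rho)=0 .
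\end{equation}
Let $q_{jk}=\ord_x(y_j-y_k)>0$, and let $\Delta$ be the real symmetric matrix given by $(\Delta c)_j=\sum_{k\neq j}q_{jk}(c_j-c_k)$. Its quadratic form is $\sum_{j<k}q_{jk}(c_j-c_k)^2$, so it is positive definite on the invariant hyperplane $\sum c_j=0$. Writing h.o.t.\ for terms of higher order, we have
\begin{equation}\label{lead}
\cL(c\,x^p+\hot)=(\Delta c\,x^p+\hot)\frac{dx}{x}.
\end{equation}

Every element of $\Omb$ equals $dh$ for a unique $h\in\cK$ with $\ord h>0$. We define
\[
\cJ:\Omb\to\Omb,\quad\cJ(dh)=\cL h,\qquad\mbox{and}\qquad\tOm_f=\sum_{k\ge0}\cJ^k\Omega_f .
\]
The link with $H''$ is given by the meromorphic forms on $(\CC^2,0)$
\[
\vartheta_\rho=\sum_j\rho_j\ell_j,\qquad\mbox{where}\ \rho\in\cK\ \mbox{and}\ \ell_j=d\log(y-y_j).
\]

\begin{lemma}\label{forms}
For any reduced Weierstrass polynomial $f$ and any $\rho\in\cK$:
\begin{enumerate}
\item $f\vartheta_\rho\in\Omega^1$ if and only if $\rho\in\Omega_f^\perp$.
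\item $d\vartheta_\rho=\sum_jd\rho_j\wedge\ell_j$ \ and \ $\frac{df}{f}\wedge\vartheta_\rho=\sum_j(\cL\rho)_j\wedge\ell_j$.
\item $\cJ(d\cO_f)\subseteq\Omega_f$.
\end{enumerate}
\end{lemma}

\Dem 1. The coefficients of $f\vartheta_\rho$ lie in $\CC\{x\}[x^{-1}][y]$. Expanding at $y=\infty$ gives
\[
\vartheta_\rho=\sum_{a\ge0}y^{-a-1}\Big(\sum_j\rho_jy_j^a\,dy-\sum_j\rho_jy_j^a\,dy_j\Big).
\]
As $f$ is a unit of $\CC\{x\}((y^{-1}))$, the form $f\vartheta_\rho$ is holomorphic if and only if all $\Tr(\rho y^a)$ and $\Tr(\rho y^ady)$ are holomorphic in $x$. This means that $\Res(\rho x^by^adx)=\Res(\rho x^by^ady)=0$ for all $a,b\ge0$.

2. The first formula is clear. For the second, use $df/f=\sum_k\ell_k$ and the identity
\[
\ell_k\wedge\ell_j=d\log(y_j-y_k)\wedge(\ell_j-\ell_k)\qquad(j\ne k).
\]

3. Let $h\in\CC\{x\}[y]$ and $P=\frac{h(x,y)-h(x,z)}{y-z}\in\CC\{x\}[y,z]$. Then
\[
(\cL h)_j=\sum_{k=1}^nP(x,y_j,y_k)(dy_j-dy_k).
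\]
Since $\sum_ky_k^a\in\CC\{x\}$ and $\sum_ky_k^a\,dy_k\in\CC\{x\}dx$, we get $\cL h\in\Omega_f$.
\cqd

We also need a variant of Weierstrass division.

\begin{lemma}\label{division}
Let $\sigma>0$. Every element of $\cO_2$ can be written uniquely as $fh_y+\sigma f_yh+R$, with $h\in\cO_2$ and $R\in\CC\{x\}[y]$ of degree at most $n-2$.
\end{lemma}

\Dem The statement is true with $y^n$ in place of $f$. In that case $h$ is obtained by the operator $S$ that sends $x^ay^{b+n-1}$ to $x^ay^b/(b+n\sigma)$ and kills the monomials of degree at most $n-2$ in $y$. So, with $F=f-y^n$, it suffices to prove that $1+E$ is bijective on $\cO_2$, where $E=F\partial_yS+\sigma F_yS$.

Consider the Banach algebra defined by the norm $\|\sum c_{ab}x^ay^b\|=\sum|c_{ab}|\varepsilon^ar^b$. The norms of $S$ and $\partial_yS$ are at most $r^{1-n}/n\sigma$ and $r^{-n}$. Since $x$ divides $F$, for each $r$ we have $\|E\|<1$ when $\varepsilon$ is small enough. Every germ belongs to one of these algebras, and the lemma follows.
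\cqd

Let $\cK^0$ be the kernel of $\Tr$, and put $\Ob^0=\Ob\cap\cK^0$ and $\cP=\Omega_f^\perp\cap\cK^0$. The map $\cL:\cK^0\to\cK^0dx$ is linear over the field $\CC\{x\}[x^{-1}]$ and preserves orders by (\ref{lead}). Hence it is bijective, and we may define the operator $D=-\cL^{-1}d$ on $\cK^0$. It satisfies
\begin{equation}\label{leadD}
D(c\,x^{-p}+\hot)=p\,\Delta^{-1}c\,x^{-p}+\hot
\end{equation}

\begin{lemma}\label{ode}
For $\sigma>0$, the operator $D-\sigma$ is bijective on $\Ob^0$.
\end{lemma}

\Dem Put $x=z^{n!}$. Then $\cL\rho=M(z)\rho\,dx/x$ for a holomorphic matrix $M$ with $M(0)=\Delta$. On the hyperplane $\sum c_j=0$, the equation $(D-\sigma)\rho=\psi$ reads
\[
\frac{z}{n!}\frac{d\rho}{dz}+\sigma M(z)\rho=-M(z)\psi .
\]
The matrices $k/n!+\sigma\Delta$, for $k\ge0$, are invertible on this hyperplane. So there is a unique power series solution. It converges, because formal solutions at a singular point of the first kind are convergent (see \cite[Chapter 4]{CL}). By uniqueness its entries are permuted like those of $\psi$, so it lies in $\Ob^0$.
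\cqd

Let $\rho\in\cP$. By item 1 of Lemma \ref{forms}, the poles of $df\wedge\vartheta_\rho$ lie in $f=0$. By item 2, they lie in $x=0$. So this form is holomorphic, and we get a linear map
\[
\Psi:\cP\longrightarrow H'',\qquad\Psi(\rho)=[df\wedge\vartheta_\rho]=\Big[f\sum_j(\cL\rho)_j\wedge\ell_j\Big].
\]
We have $\partial_tt\,\Psi(\rho)=[d(f\vartheta_\rho)]=\Psi(\rho)+[f\sum_jd\rho_j\wedge\ell_j]$. Consequently,
\begin{equation}\label{inter}
t\partial_t\Psi(\rho)=-\Psi(D\rho)\qquad\mbox{whenever}\ \rho,\,D\rho\in\cP .
\end{equation}

\begin{proposition}\label{iso}
For $\sigma>0$, the map $\Psi$ is an isomorphism from $\cP\cap\ker(D-\sigma)$ onto $K_\sigma$.
\end{proposition}

\Dem The image lies in $K_\sigma$ by (\ref{inter}). Suppose that $D\rho=\sigma\rho$ and $df\wedge\vartheta_\rho=df\wedge dh$ with $h\in\cO_2$. At the points of $y=y_j$, the left side equals $(\cL\rho)_j\wedge df$. Thus $dh=-\cL\rho=d\rho/\sigma$ on the curve. Hence $\rho\in\Ob^0$, and $\rho=0$ by Lemma \ref{ode}. This proves injectivity.

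Now let $[\omega]\in K_\sigma$, and choose $\eta\in\Omega^1$ with $d\eta=(1-\sigma)\omega$. The element $[f\omega]-[df\wedge\eta]$ lies in $\cV^{>0}$ and is killed by $\partial_t$, so it is zero. After adding an exact form to $\eta$, we have
\begin{equation}\label{closed}
f\omega=df\wedge\eta,\qquad\mbox{and therefore}\qquad d(f^{\sigma-1}\eta)=0 .
\end{equation}
Given $h\in\cO_2$, we may subtract $f\,dh+\sigma h\,df$ from $\eta$ and $df\wedge dh$ from $\omega$. This preserves $[\omega]$ and both equations in (\ref{closed}). By Lemma \ref{division}, we can thus assume that $\eta=A\,dx+B\,dy$, where $B$ is a polynomial of degree at most $n-2$ in $y$.

Put $\rho=B/f_y\in\cK$. Lagrange interpolation gives $B/f=\sum_j\rho_j/(y-y_j)$, and the degree bound gives $\Tr\rho=0$. Since $f$ divides $df\wedge\eta$, the function $A/f_y$ equals $-\rho_j\,dy_j/dx$ on $y=y_j$. Dividing $A$ by $f$, with quotient $q\in\cO_2$, and interpolating the remainder, we obtain
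\[
\eta=f(\vartheta_\rho+q\,dx).
\]
In particular $\rho\in\cP$, by Lemma \ref{forms}. Write $d\rho+\sigma\cL\rho=\psi\,dx$. By item 2 of that lemma, the second equation in (\ref{closed}) becomes
\[
\sum_j\psi_j\,\frac{f}{y-y_j}=fq_y+\sigma f_yq .
\]
The left side is a polynomial of degree at most $n-2$ in $y$, because $\Tr\psi=0$. The uniqueness in Lemma \ref{division} gives $q=0$ and $\psi=0$. Hence $D\rho=\sigma\rho$ and $\Psi(\rho)=[\omega]$.
\cqd

We arrive at the main result for reduced curves.

\begin{theorem}\label{main}
Let $f$ be a reduced Weierstrass polynomial defining a singular curve. The operator induced by $\cJ$ on $\Omb/\tOm_f$ is invertible and diagonalizable. The inverses of its eigenvalues, counted with multiplicity, are the positive elements of $\cE_f$. The other elements are given by $\mm(0)=\dd(0)$ and by (\ref{sum}).
\end{theorem}

\Dem The space $X=\tOm_f^\perp/\Ob$ is dual to $\Omb/\tOm_f$. Any $\rho\in\tOm_f^\perp$ is orthogonal to $\CC\{x\}dx$, so its trace is holomorphic. Subtracting $\frac1n\Tr\rho$, we see that $X=Y/\Ob^0$, where $Y=\tOm_f^\perp\cap\cK^0\subseteq\cP$.

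For $\rho\in\cK^0$ and $\theta=dh$ with $\ord h>0$, the symmetry (\ref{sym}) yields
\begin{equation}\label{transpose}
\Res(D\rho\cdot\cJ\theta)=\Res(h\,\cL D\rho)=-\Res(h\,d\rho)=\Res(\rho\,\theta).
\end{equation}
By (\ref{leadD}), $D$ is bijective on $\cK^0/\Ob^0$, and its eigenvalues there are positive real numbers. By (\ref{transpose}), $D^{-1}$ preserves $X$ and acts on it as the transpose of $\cJ$. As $X$ has finite dimension, $D$ preserves $X$, and hence $Y$. It remains to show that $D$ is diagonalizable on $X$ and that each $\sigma>0$ has multiplicity $\mm(\sigma)$.

Let $Y_\sigma$ be the generalized $\sigma$-eigenspace of $D$ in $Y$. By Lemma \ref{ode}, it maps isomorphically onto the corresponding subspace of $X$. By (\ref{inter}), the kernel of $\Psi$ on $Y_\sigma$ is $D$-stable. It contains no eigenvector by Proposition \ref{iso}, so it is zero. Again by (\ref{inter}), $\Psi(Y_\sigma)$ is a $t\partial_t$-stable subspace of $H''\cap C_{-\sigma}$. By Proposition \ref{duality} it lies in $K_\sigma$. Therefore $Y_\sigma\subseteq\cP\cap\ker(D-\sigma)$.

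Conversely, let $\rho\in\cP$ satisfy $D\rho=\sigma\rho$. For $\theta\in\Omega_f$, equation (\ref{transpose}) gives $\Res(\rho\,\cJ^k\theta)=\sigma^{-k}\Res(\rho\,\theta)=0$, so $\rho\in Y$. Thus $Y_\sigma=\cP\cap\ker(D-\sigma)$. By Propositions \ref{iso} and \ref{duality}, this space has dimension $\mm(\sigma)$.
\cqd

Only leading terms are needed to read off these eigenvalues. For a subspace $M\subseteq\Omb$ and a rational $p>0$, let $\ini_p(M)$ be the space of vectors $c\in\CC^n$ such that $M$ contains a form $(c\,x^p+\hot)\,dx/x$.

\begin{corollary}\label{reduced}
The positive exponents of $f$ are the numbers $p/N$, where $p>0$ and $N$ runs through the eigenvalues of $\Delta$ on $\ini_p(\Omb)/\ini_p(\tOm_f)$, with multiplicity. A given $p$ contributes at most $\dim\ini_p(\Omb)/\ini_p(\Omega_f)$ exponents. This bound is attained if $\ini_{p'}(\Omega_f)=\ini_{p'}(d\cO_f)$ for all $p'\le p$.
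\end{corollary}

\Dem By (\ref{lead}), $\cJ$ preserves the order filtration and acts as $\Delta/p$ on leading vectors of order $p$. The first two assertions follow from Theorem \ref{main} and $\Omega_f\subseteq\tOm_f$. Under the last hypothesis, $M=d\cO_f+\{\theta;\ \ord\theta>p\}$ contains $\Omega_f$. It is then $\cJ$-stable, by item 3 of Lemma \ref{forms}. So $\tOm_f\subseteq M$ and $\ini_p(\tOm_f)=\ini_p(d\cO_f)$.
\cqd

\section{Plane branches}

Assume now that $f$ is irreducible, with a primitive parameterization $x=T^{v_0}$, $y=y(T)=T^{v_1}+\hot$, where $v_0<v_1$ and $v_0\nmid v_1$. The {\it value} of a function $h(T)$, and of the form $h(T)\,dT/T$, is $\nu=\ord_Th$. Let $\Gamma_f$, $\Lambda_f$ and $\tL_f$ be the sets of values of the nonzero elements of $\cO_f$, $\Omega_f$ and $\tOm_f$. Then
\[
\Gamma_f\setminus\{0\}\subseteq\Lambda_f\subseteq\tL_f\qquad\mbox{and}\qquad\Gamma_f+\Lambda_f\subseteq\Lambda_f .
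\]

Let $\beta_1<\cdots<\beta_g$ be the characteristic exponents and $v_0,\ldots,v_g$ the minimal generators of $\Gamma_f$. Put $e_i=\gcd(v_0,\ldots,v_i)$ and $n_i=e_{i-1}/e_i$. We recall from \cite{Za} that $v_1=\beta_1$ and $v_{i+1}=n_iv_i+\beta_{i+1}-\beta_i$. Setting $\delta_1=\beta_1$ and $\delta_k=\beta_k-\beta_{k-1}$ for $k>1$, these relations say that
\[
N_i:=e_{i-1}v_i=\sum_{k=1}^i\delta_ke_{k-1}\qquad(1\le i\le g).
\]
We also put $N_0=0$ and, for an integer $\gamma$, we write $i(\gamma)=\min\{i;\ e_i\mid\gamma\}$. In the variable $T$,
\begin{equation}\label{LT}
\cL h=\sum_{\zeta^{v_0}=1,\ \zeta\ne1}\big(h(T)-h(\zeta T)\big)\,d\log\big(y(T)-y(\zeta T)\big).
\end{equation}

Values like those in item 2 below were obtained from semiroots in \cite{AH}. We include a short proof.

\begin{lemma}\label{values} $ $
\begin{enumerate}
\item For $\gamma>0$, we have $\cJ\big(T^\gamma\frac{dT}{T}\big)=\big(\frac{N_{i(\gamma)}}{\gamma}T^\gamma+\hot\big)\frac{dT}{T}$.
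\item If $1\le j\le g$ and $c\ge0$ is a multiple of $e_{j-1}$, then $v_j+c\in\Lambda_f$.
\end{enumerate}
\end{lemma}

\Dem For $\zeta^{v_0}=1$, let $b_j(\zeta)$ be the sum of the $\delta_k$ with $k\le j$ and $\zeta^{e_{k-1}}=1$. Summing over each group of $e_{k-1}$-th roots of unity, we get, for any integer $c$,
\begin{equation}\label{char}
\sum_{\zeta^{v_0}=1}\zeta^c\,b_j(\zeta)=\sum_{k\le j,\ e_{k-1}\mid c}\delta_ke_{k-1}.
\end{equation}

1. For $\zeta\ne1$, the series $y(T)-y(\zeta T)$ has order $b_g(\zeta)$. So the coefficient of $T^\gamma dT/T$ in $\cL(T^\gamma)$ is $\sum_\zeta(1-\zeta^\gamma)b_g(\zeta)$. By (\ref{char}), this equals $N_{i(\gamma)}$.

2. Let $\bar y(T)$ be the sum of the terms of $y(T)$ of degree less than $\beta_j$. Let $f_j$ be the Weierstrass polynomial whose roots are the distinct series $\bar y(\zeta T)$. Each of them occurs for $e_{j-1}$ values of $\zeta$. The order of $y(T)-\bar y(\zeta T)$ is $b_j(\zeta)$, so (\ref{char}) gives $\nu(f_j)=N_j/e_{j-1}=v_j$.

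The function $\rho=T^c$ is holomorphic on the normalization of $f_j=0$, hence lies in $\Omega_{f_j}^\perp$. By Lemma \ref{forms} applied to $f_j$, the form $f_j\vartheta_\rho$ is holomorphic. Its restriction to $\mathcal{C}_f$ is
\[
\frac{f_j}{e_{j-1}}\sum_{\zeta^{v_0}=1}(\zeta T)^c\,d\log\big(y(T)-\bar y(\zeta T)\big).
\]
The coefficient of $T^cdT/T$ in the sum is given by (\ref{char}). It is positive, since the term $k=j$ occurs. So this form has value $v_j+c$.
\cqd

Every integer $\gamma$ has a unique expression $\gamma=\sum_{j=0}^gs_jv_j$ with $s_0\in\mathbb{Z}$ and $0\le s_j<n_j$ for $j\ge1$, and $\gamma\in\Gamma_f$ if and only if $s_0\ge0$. The multiples of $e_i$ are the integers with $s_j=0$ for all $j>i$ (cf.\ \cite{Za}). Write $\gamma_i=\sum_{j\le i}s_jv_j$.

If $\gamma$ is a {\it gap}, that is, $\gamma\in\NN\setminus\Gamma_f$, then $\gamma_0<0<\gamma_g$. The $\gamma_i$ are nondecreasing, and by uniqueness none of them is zero. So there is exactly one $l$ with $\gamma_{l-1}<0<\gamma_l$. We call it the {\it level} of $\gamma$ and define
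\begin{equation}\label{sigma}
\sigma_\gamma=\frac{s_0v_0+\cdots+s_lv_l}{e_{l-1}v_l}+\sum_{j>l}\frac{s_j}{e_{j-1}} .
\end{equation}
For $g=1$ this is $\gamma/v_0v_1$.

\begin{proposition}\label{spectrum}
As multisets, $\cS_f=\{\pm\sigma_\gamma;\ \gamma\in\NN\setminus\Gamma_f\}$. If $\gamma$ is a gap and $\gamma\notin\Lambda_f$, then $\sigma_\gamma=\gamma/N_{i(\gamma)}$.
\end{proposition}

\Dem By M.~Saito \cite[Theorem 1.5]{Sa2}, the spectrum consists, with multiplicity, of the numbers
\begin{equation}\label{saito}
1-\frac1{e_l}\Big(\frac a{n_l}+\frac{b\,e_l}{v_l}+r\Big)
\end{equation}
and their opposites. Here $1\le l\le g$, and $a,b,r$ are integers with $a,b\ge1$, $\frac a{n_l}+\frac{be_l}{v_l}<1$ and $0\le r<e_l$.

Fix $l$. To an integer $\gamma$ with $\gamma_{l-1}<0$ we associate
\[
a=n_l-s_l,\qquad b=-\frac{\gamma_{l-1}}{e_{l-1}},\qquad r=e_l-1-\sum_{j>l}s_j\frac{e_l}{e_{j-1}} .
\]
Since $e_l/e_{j-1}=n_{l+1}\cdots n_{j-1}$, this is a bijection onto the triples with $1\le a\le n_l$, $b\ge1$ and $0\le r<e_l$. We have $1-\frac a{n_l}-\frac{be_l}{v_l}=\frac{\gamma_l}{n_lv_l}$. So the triples in Saito's formula correspond to the gaps of level $l$, and (\ref{saito}) equals $\sigma_\gamma$.

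Now let $\gamma\notin\Lambda_f$ be a gap and $i=i(\gamma)$. Then $i\ge1$, $s_i\ge1$ and $\gamma=(v_i+\gamma_{i-1})+(s_i-1)v_i$. If $\gamma_{i-1}\ge0$, item 2 of Lemma \ref{values} would give $\gamma\in\Lambda_f$. Hence $\gamma$ has level $i$, and (\ref{sigma}) reduces to $\gamma/N_i$.
\cqd

\section{The sets $\tL_f$ and $\cR_f$ for $\Gamma_f=\langle v_0,\ldots,v_g\rangle$}

Combining the two previous sections, we find that $\tL_f$ records exactly which spectral numbers are lowered.

\begin{theorem}\label{branch}
Let $\mathcal{C}_f$ be any singular plane branch. As multisets,
\[
\cE_f=\{-\sigma_\gamma;\ \gamma\in\NN\setminus\Gamma_f\}\ \sqcup\
\{\sigma_\gamma-1;\ \gamma\in\tL_f\setminus\Gamma_f\}\ \sqcup\
\{\sigma_\gamma;\ 0<\gamma\notin\tL_f\}.
\]
Moreover, $\Lambda_f\subseteq\tL_f$ and $\min\tL_f\setminus\Gamma_f=\lambda_1$.
\end{theorem}

\Dem The forms $T^\gamma dT/T$ with $0<\gamma\notin\tL_f$ give a basis of $\Omb/\tOm_f$. By Lemma \ref{values}, the matrix of $\cJ$ in this basis is triangular, with diagonal entries $N_{i(\gamma)}/\gamma$. These $\gamma$ are gaps outside $\Lambda_f$, so the entries equal $1/\sigma_\gamma$ by Proposition \ref{spectrum}. By Theorem \ref{main}, the third multiset is the positive part of $\cE_f$. Then Proposition \ref{spectrum} and (\ref{sum}) give $\mm(0)=\dd(0)=0$ and
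\[
\mm(\sigma-1)=\dd(\sigma-1)+\sharp\{\gamma\in\tL_f\setminus\Gamma_f;\ \sigma_\gamma=\sigma\}\qquad(0<\sigma<1).
\]
This proves the formula.

The space $d\cO_f+\{\theta;\ \nu(\theta)\ge\lambda_1\}$ contains $\Omega_f$, so it is $\cJ$-stable by item 3 of Lemma \ref{forms}. Hence it contains $\tOm_f$, and no gap smaller than $\lambda_1$ lies in $\tL_f$.
\cqd

The monodromy of a branch has finite order \cite{Le}, so $\widetilde b_f$ has simple roots and the theorem determines $b_f$ itself. Since $\Omega_f$ contains all forms of value at least $\mu_f$, the computation of $\tL_f$ from (\ref{LT}) is linear algebra in dimension $\mu_f-1$.

The following consequences are immediate. Items 1 and 2 extend (\ref{GH}) to all branches. Item 4 extends the recovery of $\lambda_1$ in \cite{AM}; its hypothesis always holds for $g=1$.

\begin{corollary}\label{explicit}
Let $\mathcal{C}_f$ be a singular plane branch.
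\begin{enumerate}
\item For every $\lambda\in\Lambda_f\setminus\Gamma_f$, we have $-\sigma_\lambda\in\cR_f$. More precisely, for $0<\sigma<1$,
\[
\mm(\sigma-1)\ \ge\ \dd(\sigma-1)+\sharp\{\lambda\in\Lambda_f\setminus\Gamma_f;\ \sigma_\lambda=\sigma\}.
\]
\item For every gap $\gamma<\lambda_1$, we have $-\sigma_\gamma-1\in\cR_f$.
\item Every root smaller than $-1$ equals $-1-\gamma/N_{i(\gamma)}$ for some gap $\gamma\notin\Lambda_f$.
\item If the spectral numbers are pairwise distinct, then $\Gamma_f$ and $\cR_f$ determine $\tL_f$, and $\lambda_1$ is the least gap $\gamma$ with $-\sigma_\gamma-1\notin\cR_f$.
\end{enumerate}
\end{corollary}

The Tjurina number satisfies $\mu_f-\tau_f=\sharp\Lambda_f\setminus\Gamma_f$ (see \cite[Section 3]{GH}), and Hertling and Stahlke \cite{HS} proved that $\dim\widetilde{H''}/H''\ge\mu_f-\tau_f$. For branches we can now give the difference.

\begin{corollary}
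For a plane branch, $\dim\widetilde{H''}/H''=\mu_f-\tau_f+\sharp\tL_f\setminus\Lambda_f$. Thus the inequality of Hertling and Stahlke is an equality if and only if $\cJ\Omega_f\subseteq\Omega_f$.
\end{corollary}

\Dem By (\ref{split}), $\dim\widetilde{H''}/H''=\dim\widetilde U-\dim U$ is the number of negative exponents minus the number of negative spectral numbers. By Theorem \ref{branch}, this is $\sharp\tL_f\setminus\Gamma_f$.
\cqd

\begin{remark}
Although $\cJ$ depends on the coordinates, $\tL_f$ is an analytic invariant. By duality, a positive integer $\gamma$ is outside $\tL_f$ if and only if $-\gamma$ is a value of $Y=\Ob^0\oplus\bigoplus_\sigma Y_\sigma$. By (\ref{leadD}), the value of an eigenvector of $D$ determines its eigenvalue, so the $Y_\sigma$ have disjoint sets of values. The proof of Proposition \ref{iso} then gives the following criterion: $\gamma\notin\tL_f$ if and only if there are $0<\sigma<1$ and $\eta=A\,dx+B\,dy\in\Omega^1$ such that $f^{\sigma-1}\eta$ is closed and the residue $B/f_y$ of $\eta/f$ has value $-\gamma$. This condition is unaffected by coordinate changes and by replacing $(f,\eta)$ with $(uf,u^{1-\sigma}\eta)$ for a unit $u$.
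\end{remark}

\begin{example}
Let $\Gamma_f=\langle4,6,v_2\rangle$. The gaps $2$ and $v_2+2$ have level $1$, with $\sigma_2=\frac1{12}$ and $\sigma_{v_2+2}=\frac7{12}$. The other gaps are the odd numbers $\gamma<v_2$, with $\sigma_\gamma=\frac{\gamma}{2v_2}$. The set $\Lambda_f\setminus\Gamma_f=\{v_2-2,v_2+2\}$ (see \cite{GH}) contains all gaps from $\lambda_1$ on, so $\tL_f=\Lambda_f$. The lowered spectral numbers are $\frac{v_2-2}{2v_2}$ and $\frac7{12}$, in agreement with \cite{ACLM}.

For $\Gamma_f=\langle6,9,v_2\rangle$, the set $\Lambda_f\setminus\Gamma_f$ contains $v_2\pm3$, $2v_2\pm3$ and at least one further element $\lambda$ (see \cite[Example 3.4]{GH}). The first four values give the roots $-\frac{v_2-3}{3v_2}$, $-\frac7{18}$, $-\frac{2v_2-3}{3v_2}$ and $-\frac{13}{18}$. Each further $\lambda$ has level $2$ and gives the root $-\frac{\lambda}{3v_2}$.
\end{example}

\section{Roots shared by a $\Sigma_{\Gamma,\Lambda}$-stratum}

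Let $\Sigma_{\Gamma,\Lambda}$ be the set of branches with semigroup $\Gamma$ and value set of differentials $\Lambda$. All its members have the roots $\sigma_\gamma-1$, for $\gamma\in\NN\setminus\Gamma$, and the roots in items 1 and 2 of Corollary \ref{explicit}. Call these the {\it expected roots}. The table in \cite[Section 5]{GH} shows that for $\Gamma=\langle6,7\rangle$ a stratum has no other shared root. In general there are others, on both sides of $-1$.

\begin{proposition}\label{strata} $ $
\begin{enumerate}
\item Let $k\ge1$, $v=4k+5$ and $\Gamma=\langle4,v\rangle$. There is a nonempty stratum $\Sigma_{\Gamma,\Lambda}$ all of whose members have the $k$ roots $-\frac{2v+1-4j}{4v}$, for $1\le j\le k$. None of these roots is expected.
\item For $\Gamma=\langle4,13\rangle$, there is a nonempty stratum all of whose members have the root $-\frac{75}{52}$, which is not expected.
\end{enumerate}
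\end{proposition}

\Dem Take $w=1$ in the first case, and $w=5$, $k=1$ in the second. In both cases $\Gamma=\langle 4,v\rangle$ with $v=4k+4+w\equiv1\pmod4$. Consider the branches
\begin{equation}\label{family}
x=T^4,\qquad y=T^v+T^{v+w}+c\,T^{v+w+1}+\hot
\end{equation}
By \cite[Theorem 2.1]{HH}, any branch with semigroup $\Gamma$ and $\lambda_1=v+w+4=2v-4k$ is analytically equivalent to one of these. For $0\le j\le k$, put
\[
\theta_j=x^{k-j}\Big(x\,dy-\frac v4\,y\,dx\Big)=\big(w\,T^{2v-4j}+(w+1)c\,T^{2v-4j+1}+\hot\big)\frac{dT}{T}.
\]
Cartan's formula for the vector field $4x\partial_x+vy\partial_y$ shows that $\Omega_f=d\cO_f+\cO_f\theta_k$. As $2v-4k$ is a gap, every branch (\ref{family}) has $\lambda_1=2v-4k$. Furthermore,
\[
\theta_0-\frac wv\,y\,dy=(\kappa\,T^{2v+1}+\hot)\frac{dT}{T},\qquad
\kappa=\begin{cases}2c-\frac{2v+1}{v}&\mbox{if }w=1,\\ 6c&\mbox{if }w=5.\end{cases}
\]

We claim that the gap $2v+1$ belongs to $\Lambda_f$ if and only if $\kappa\ne0$. One direction is clear. If $\kappa=0$, then modulo forms of value greater than $2v+1$, every element of $\Omega_f$ equals $dh+\sum_{j=1}^kc_j\theta_j$ with $h\in\cO_f$ and $c_j\in\CC$. The values of $\theta_1,\ldots,\theta_k$ are distinct gaps below $2v$. So a nonzero form of this kind has value in $\Gamma$ or below $2v$, which proves the claim.

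Let $\Lambda$ be the value set of some branch (\ref{family}) with $\kappa=0$. By the claim, every member of $\Sigma_{\Gamma,\Lambda}$ is equivalent to a branch (\ref{family}) with $\kappa=0$. Fix such a branch.

1. Here $2c=(2v+1)/v$. For $\zeta^4=1$, $\zeta\ne1$, we have
\[
d\log\big(y(T)-y(\zeta T)\big)=\big(v+(1+\zeta)T+\hot\big)\frac{dT}{T}.
\]
Let $1\le j\le k$ and $\gamma=2v+1-4j\equiv3\pmod4$. The primitive of $\theta_j$ is $\frac{T^{\gamma-1}}{\gamma-1}+\frac{2c\,T^\gamma}{\gamma}+\hot$, so (\ref{LT}) gives
\[
\cJ\theta_j=\Big(\frac{4v}{\gamma-1}T^{\gamma-1}+\Big(\frac4{\gamma-1}+\frac{8cv}{\gamma}\Big)T^\gamma+\hot\Big)\frac{dT}{T}.
\]
Therefore
\[
\frac{\gamma-1}{4v}\,\cJ\theta_j-\theta_j=\Big(-\frac{4j}{v\gamma}\,T^\gamma+\hot\Big)\frac{dT}{T}.
\]
Thus $\gamma\in\tL_f\setminus\Gamma$, and $-\gamma/4v\in\cR_f$ by Theorem \ref{branch}. This root is not expected. Indeed, $\gamma\notin\Lambda$ because $\gamma+4j\notin\Lambda$, and $4v-\gamma=v+(v-1+4j)$ is not a gap.

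2. Here $c=0$. So $\theta_1=(5T^{22}+O(T^{24}))\,dT/T$, and the logarithmic differentials in (\ref{LT}) equal $(13+O(T^5))\,dT/T$. Hence $\cJ\theta_1-\frac{52}{22}\theta_1$ has value at least $24$. It follows, with item 3 of Lemma \ref{forms}, that
\[
d\cO_f+\CC\,\theta_1+\{\theta;\ \nu(\theta)\ge24\}
\]
is a $\cJ$-stable space containing $\Omega_f$. It has no element of value $23$. So $23\notin\tL_f$, and $-1-\frac{23}{52}\in\cR_f$ by Theorem \ref{branch}. This root is not expected, since $23>\lambda_1=22$.
\cqd

For instance, $k=1$ in item 1 gives $\Gamma=\langle4,9\rangle$ and $\Lambda\setminus\Gamma=\{14,23\}$. Every branch of this stratum has the root $-\frac{15}{36}$, although $15\notin\Lambda$.

\end{document}
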